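# Scattering below the ground state for the Zakharov system in dimension $d=3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finite energy solution of the three dimensional Zakharov system which lies below the ground state is shown to scatter. No symmetry, localisation or extra regularity is assumed, and the threshold is sharp. We also prove that a bounded solution of any size scatters as soon as the $L^4$ norm of its Schrödinger part tends to zero along a sequence of times.

## 1. Introduction

We study the long time behaviour of the Zakharov system
$$i\partial_tu+\Delta u=nu,\qquad \partial_t^2n-\Delta n=\Delta|u|^2 \tag{1.1}$$
on $\mathbb R^{1+3}$, with data in the energy space,
$$(u,n,\partial_tn)(0)=(u_0,n_0,n_1)\in H^1\times L^2\times\dot H^{-1}. \tag{1.2}$$
The system goes back to Zakharov [26]. It couples the envelope $u$ of a Langmuir wave to the real valued fluctuation $n$ of the ion density, and it conserves
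$$M=\|u\|_2^2,\qquad E=\|\nabla u\|_2^2+\tfrac12\|n\|_2^2+\tfrac12\|\partial_tn\|_{\dot H^{-1}}^2+\int n|u|^2 .$$
Let $Q$ be the positive radial solution of $-\Delta Q+Q=Q^3$ and put $m_Q=\|Q\|_2^2$. The standing wave $(e^{it}Q,-Q^2)$ has $M=E=m_Q$ and $\|\nabla Q\|_2^2=3m_Q$.

### 1.1. Known results

The local theory for $d\leqslant3$ was developed in [5, 11, 3] and brought to its sharp range, up to endpoints, by Sanwal [22]. Much less is known about asymptotics in $d=3$. Scattering of small solutions was proved for radial data by Guo and Nakanishi [13], for data with an angular derivative in [12], and for localised data by Hani, Pusateri and Shatah [18]. For radial data, Guo, Nakanishi and Wang [15] proved scattering below the ground state, and [14] treats energies above it.

Without symmetry, scattering below the ground state is known for the cubic Schrödinger equation [9]. For (1.1) in $d=4$ it was recently obtained by Candy and Nakanishi [8], building on [7, 6]. They point out that for $d=3$ even small data scattering in the energy space is open. We settle the problem for all data below the ground state.

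**Theorem 1.1.** *Suppose that the data (1.2) satisfy*
$$ME<m_Q^2,\qquad M\|\nabla u_0\|_2^2<3m_Q^2. \tag{1.3}$$
*Then the solution is global and scatters: as $t\to\pm\infty$ it approaches, in $H^1\times L^2\times\dot H^{-1}$, a solution of the free Schrödinger and wave equations.*

The main step holds at every energy.

**Theorem 1.2.** *Let a solution be bounded in the energy space on $[0,\infty)$. If $\liminf_{t\to\infty}\|u(t)\|_4=0$, then it scatters as $t\to\infty$.*

**Remark 1.3.** **(i)** The standing wave shows that the bound on $ME$ is sharp. The proof uses compactness and gives no rate of convergence.

**(ii)** Two interactions are scale invariant at large times in $d=3$. The first is between low frequency waves in $L^2$ and Schrödinger frequencies near the *sonic sphere* $|\xi|=\frac12$. It resembles the one dimensional equation with a potential in $L^2_t\dot H^{-1/2}_x$, studied by Hadama [17]. We control it through the second Duhamel iterate, an idea taken from rough path theory [19]. The second is the resonance of three collinear frequencies. It remains nonlinear for solutions with arbitrarily small $L^4$ norm. So Theorem 1.2, unlike the related criterion of Tao [24], needs a large data theorem for a limit system. We prove one with an exponentially weighted version of Bony's functional [4].

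**(iii)** The virial functional in section 8 is that of [15]. The separation of subsonic and supersonic trajectories, and the use of $|u|^2\geqslant0$ to exclude the latter, are due to [8]. The variational inequality needed for $d=3$ is Lemma 8.1.

#### 1.1.1. Outline

Section 2 fixes the notation and lists the tools. Sections 3 and 4 contain the multilinear estimates away from and near the sonic sphere, and section 5 deduces bounds for the Duhamel integrals. The limit system is studied in section 6. Theorems 1.2 and 1.1 are proved in sections 7 and 8.

## 2. Notation and preliminaries

The constants $\delta>0$ and $C$ may change from line to line, and $c_0$ is a small fixed dyadic number. We ignore factors of $2\pi$, except in Lemma 8.1.

### 2.1. Reduced system

With $v=n+i|\nabla|^{-1}\partial_tn\in L^2$ the system becomes
$$i\partial_tu+\Delta u=(\operatorname{Re}v)u,\qquad i\partial_tv-|\nabla|v=|\nabla||u|^2. \tag{2.1}$$
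It is locally well-posed in $H^1\times L^2$, with persistence of regularity [5, 11], and bounded weak solutions are unique [20]. We have $E\geqslant\|\nabla u\|_2^2-\frac12\|u\|_4^4$ and, by [25],
$$\|u\|_4^4\leqslant \frac4{3\sqrt3\,m_Q}\|u\|_2\|\nabla u\|_2^3. \tag{2.2}$$
By continuity (1.3) is preserved, and such solutions are global and bounded.

### 2.2. Fourier multipliers

Let $\chi$ be a smooth even bump, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $\lambda\in2^{\mathbb Z}$ put $\phi_\lambda(r)=\chi(|r|/\lambda)-\chi(2|r|/\lambda)$ and $P_\lambda=\phi_\lambda(D)$. Let $\Pi_\omega$ be the projection onto $\omega^\perp$. For Schrödinger frequencies $\xi,\xi'$ write
$$\eta=\xi-\xi',\quad\omega=\eta/|\eta|,\quad\zeta=\Pi_\omega\xi,\quad\Omega=|\xi|^2-|\xi'|^2-|\eta|,$$
so that
$$\xi=\tfrac12\big(1+|\eta|+\Omega/|\eta|\big)\omega+\zeta,\qquad\xi'=\tfrac12\big(1-|\eta|+\Omega/|\eta|\big)\omega+\zeta. \tag{2.3}$$
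For two pairs $(\xi_1,\xi_2)$, $(\xi_4,\xi_3)$ with the same $\eta$, put $\Sigma=\xi_1+\xi_3=\xi_2+\xi_4$, $k=\frac12(\xi_1-\xi_3)$ and $l=\frac12(\xi_2-\xi_4)$. Then $\eta=k-l$, and the two values of $\Omega$ are
$$\Phi\pm(|k|^2-|l|^2),\qquad\Phi=\Sigma\cdot\eta-|\eta|. \tag{2.4}$$

For a symbol $m(\xi,\xi')$, let $m(z,w)$ have Fourier transform $\int m(\xi,\xi-\eta)\hat z(\xi)\overline{\hat w(\xi-\eta)}\,d\xi$. Define
$$\mathcal W_m(z,w)=\int e^{it|\nabla|}m(z,w)\,dt,\qquad\Lambda_m(v,z,w)=\int\langle m(z,w),v\rangle\,dt,\qquad \Lambda=\Lambda_1 .$$
We also write $(z_0,z_1,z_2)=(v,z,w)$. Time integrals are over bounded intervals unless stated otherwise, and all bounds are uniform in the interval. The *sonic symbol* is
$$m_s=\chi_s(\xi)\chi_s(\xi')\chi(|\eta|/c_0),\qquad\chi_s(\xi)=\chi\big((|\xi|-\tfrac12)/c_0\big).$$

A *resonant triple* of scale $\theta\leqslant1$ and width $B$ consists of three plates $\pi_0,\pi_1,\pi_2$ of dimensions $B\theta^2\times B\theta\times B\theta$ with a common unit normal $\omega$. They are centred at $\mu\omega$, $\frac{1+\mu}2\omega$ and $\frac{1-\mu}2\omega$, where $B^{-1}\leqslant\mu\leqslant B$. The multiplier $P_\pi$ is a fixed bump rescaled to equal $1$ on $\pi$.

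### 2.3. Function spaces

The *profile* of a Schrödinger function $z$ is $e^{-it\Delta}z$, and that of a wave $v$ is $e^{it|\nabla|}v$. A function is *free* if its profile is constant. The $V^p$ norm is the supremum plus the $p$-variation in $L^2$ of the right continuous profile. A *step wave* has a profile $\sum_{k\leqslant N}1_{I_k}f_k$ with disjoint intervals, and we put $[z]_q=\|(\|f_k\|_2)_k\|_{\ell^q}$. The operator $C_{\gtrsim L}$ keeps the time frequencies $\gtrsim L$ of the profile.

We use the following standard facts; see [16].

**(i)** A unit vector of $V^p$ is a sum $\sum_{j\geqslant0}2^{-j}z^j$ of step waves with $[z^j]_\infty\lesssim1$ and $O(2^{jp})$ steps. Hence a multilinear bound by $\prod[z_i]_2^{1-\delta}[z_i]_\infty^\delta$ extends to $V^p$ for some $p>2$.

**(ii)** An $L^q_t$ Strichartz estimate for free waves holds for step waves with $[z]_q$, and an $L^2_{t,x}$ estimate holds with $[\cdot]_2$. Moreover $\|C_{\gtrsim L}z\|_{L^qL^2}\lesssim L^{-1/q}[z]_q$.

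**(iii)** A bump function of $\Omega$ is an average of the factors $e^{is\Omega}$, which apply the free flows to the three profiles. Such a cutoff can be discarded.

**(iv)** If $|\Omega|\sim L$ on $\operatorname{supp}m$, then $\Lambda_m$ is a sum of three terms. In each, one factor carries $C_{\gtrsim L}$, and the other profiles are at most averaged over time translations. Let $\|m\|_i$ be the best constant in $|\Lambda_m|\leqslant C\|z_i\|_{L^2_{t,x}}$ when the other factors are free of norm one. The $i$-th term is then
$$\lesssim L^{-1/2}\|m\|_i\,[z_0]_2[z_1]_2[z_2]_2. \tag{2.5}$$

We sum over scales by level sets, as in [21]. A *$j$-atom of size $\alpha$* is a function with $|\operatorname{supp}\hat f|\leqslant2^j$ and $|\hat f|\leqslant\alpha2^{-j/2}$. *Radial atoms* are defined likewise, with $\hat f$ regarded as an $L^2(S^2)$ valued function of $|\xi|\sim1$. By decreasing rearrangement, every $f$ is a sum of $j$-atoms, $j\in\mathbb Z$, with $\sum\alpha_j^2\lesssim\|f\|_2^2$. For step waves made of atoms, $[z]_q$ is computed with the sizes.

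**Lemma 2.1.** *Let $\Lambda^n$, $n\in\mathbb Z$, be $k$-linear forms with $|\Lambda^n|\leqslant A\prod[z_i]_2$. Suppose also that*
$$|\Lambda^n|\leqslant B\prod2^{-\delta|j_i-n|}[z_i]_2^{1-\delta}[z_i]_\infty^\delta$$
*whenever each $z_i$ is made of $j_i$-atoms. Then for $0<\varepsilon<1$ and $r=\frac2{k(1-\varepsilon\delta)}$,*
$$\|(\Lambda^n)\|_{\ell^r}\lesssim_\varepsilon A^{1-\varepsilon}B^\varepsilon\prod[z_i]_2^{1-\varepsilon\delta}[z_i]_\infty^{\varepsilon\delta}.$$

*Proof.* Decompose each step into atoms, $z_i=\sum_j z_i^j$, and take the geometric mean of the two bounds. The sequence $[z_i^j]_2^{1-\varepsilon\delta}$ lies in $\ell^{2/(1-\varepsilon\delta)}$. Now apply Young's and Hölder's inequalities. ∎

### 2.4. Multilinear estimates

**Theorem 2.2** (Bejenaru [2, Theorem 1.2])**.** *Let $S_0,S_1,S_2\subset\mathbb R^4$ be compact smooth hypersurfaces with normals $N_i$, shape operators $\mathsf S_i$ and extension operators $\mathcal E_i$. Suppose that, for all choices of points, $|N_0\wedge N_1\wedge N_2|\geqslant\nu$ and $|N_0\wedge N_1\wedge N_2\wedge\mathsf S_ie|\geqslant\nu$, where $e$ is a unit vector orthogonal to the normals. Then*
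$$\Big\|\prod\mathcal E_if_i\Big\|_{L^q(\mathbb R^4)}\lesssim\prod\|f_i\|_2,\qquad q>\tfrac{14}{15}.$$
*The constant depends on $q$, $\nu$ and finitely many derivatives of the parametrisations.*

We fix $q=\frac{19}{20}$. By Khintchine's inequality the estimate holds for square functions, and therefore for step waves with the norms $[\cdot]_2$.

**Lemma 2.3** ([23, IX.1 and XI.3])**.** *Let $A\in C_c^\infty(\mathbb R^2\times\mathbb R^2)$, let $\Psi$ be smooth and real, and let $H\geqslant1$.*

**(a)** *If $\det\Psi_{xy}\neq0$ on $\operatorname{supp}A$, the kernel $Ae^{iH\Psi}$ has $L^2$ operator norm $O(H^{-1})$.*

**(b)** *Suppose $\Psi_{xy}(\nabla_x^\perp\Psi,\nabla_y^\perp\Psi)\neq0$ on $\operatorname{supp}A\cap\{\Psi=0\}$, and let $\psi\in C_c^\infty$ have mean zero. Then the kernel $AH\psi(H\Psi)$ has norm $O(H^{-1/2})$.*

*The constants are polynomial in finitely many derivatives of $A,\Psi$ and in the inverse of the lower bound.*

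The next lemma uses the pairing of opposite vertices which is familiar from sharp restriction theory [10].

**Lemma 2.4.** *Let $|m|\leqslant1$ be supported in $|\eta|\sim\mu$.*

**(a)** *Let $\mu\leqslant1$. If $|\Omega|\lesssim L$ on the support, then $\|m\|_0^2\lesssim L$. If $|\xi|,|\xi'|\gtrsim\lambda$, then $\|m\|_1^2,\|m\|_2^2\lesssim\mu^2/\lambda$.*

**(b)** *If $|\Omega|\lesssim c_0\mu^2$ and $|\zeta|\lesssim\theta$ on the support, then $\|m\|_i^2\lesssim\mu\theta^2$ for $i=0,1,2$.*

*Proof.* For $i=0$, expand the square of the $L^2_{t,x}$ norm and use (2.4). We bound the integrand by $|\hat f(\xi_1)\hat g(\xi_3)|^2+|\hat f(\xi_4)\hat g(\xi_2)|^2$. For fixed $k$ we have $\delta(|k|^2-|l|^2)\,dl=|\eta|\,d\omega$, so
$$\|m\|_0^2\lesssim\sup_{\xi_1,\xi_3}\int|m(\xi_1,\xi_2)m(\xi_4,\xi_3)|\,|\eta|\,d\omega. \tag{2.6}$$
In (a), $\omega$ lies in the band $|\Sigma\cdot\omega-1|\lesssim L/\mu$, which has area $O(L/\mu)$. In (b), it lies within $O(\theta)$ of $\xi_1/|\xi_1|$.

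For $i=1,2$, Cauchy–Schwarz gives $\|m\|_i^2\lesssim\sup\int|m|^2\delta(\Omega-\nu)\,d\eta$, with $\xi$ or $\xi'$ fixed. In (a) we integrate the delta function in the polar angle. In (b) we may restrict $\omega$ to a cap of radius $\theta$, since this splits $v$ and $z$ orthogonally. We then use $|\partial_{|\eta|}\Omega|\sim\mu$, which follows from (2.3). ∎

## 3. Multilinear estimates away from the sonic sphere

**Theorem 3.1.** *There is $p_0\in(2,\frac{21}{10})$ such that the following holds for $v,z,w$ in the unit ball of $V^{p_0}$.*

**(i)** *$|\Lambda(P_\mu v,z,w)|\lesssim\mu^{-1/3}$ for $\mu\leqslant1$, and $\lesssim\mu^{-\delta}$ for $\mu\geqslant1$.*

**(ii)** *If $v$ is free, then $|\Lambda_{1-m_s}(v,z,w)|\lesssim1$.*

**(iii)** *Let all frequencies be at most $B_0$, and those of $v$ at least $1/B_0$. Let one factor $z_i$ be the restriction of a free wave to an interval. For every $\varepsilon>0$ there is $B=B(\varepsilon,B_0)$ with*
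$$|\Lambda(v,z,w)|\leqslant\varepsilon+B\Big(\sup\theta^{-2}\|P_{\pi_i}z_i\|_{L^\infty_{t,x}}\Big)^\delta.$$
*The supremum is over resonant triples of width $B$ for which each $\pi_l$ meets the Fourier support of $z_l$.*

*Proof.* We work with step waves. Let $|\eta|\sim\mu$ and $\mu_*=\min(\mu,1)$.

**Step 1. Large $\Omega$.** Let $|\Omega|\sim L\geqslant c_0\mu^2$. If $z$ carries $C_{\gtrsim L}$, we place $(v,z,w)$ in $L^4L^4\times L^{8/3}L^2\times L^{8/3}L^4$, and similarly for $w$. If $v$ does, we use $L^4L^2\times L^{8/3}L^4\times L^{8/3}L^4$. The respective bounds are
$$L^{-3/8}\mu^{1/2}\prod[z_i]_{8/3},\qquad L^{-1/4}\prod[z_i]_{8/3}. \tag{3.1}$$
For $\mu\leqslant1$ we take the geometric mean of the second with the bound $\prod[z_i]_2$ from Lemma 2.4(a). The sum over $L$ is $O(\mu^{-1/4})$ on $V^{p_0}$.

**Step 2. Three cubes.** Let $|\zeta|\sim\theta$, and put
$$\lambda=1+\mu+\theta,\qquad\kappa=c_0\mu\theta/\lambda,\qquad L_*\sim\kappa^2/(1+\mu).$$
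Let $m_\nu=\phi_\mu(\eta)\phi_\theta(\zeta)\chi((\Omega-\nu)/L_*)$, where $|\nu|\lesssim\mu\lambda$. We claim that if the three frequencies lie in cubes of side $\kappa$, then for every $|h(t)|\leqslant1$,
$$|\Lambda_{m_\nu}(hv,z,w)|\lesssim\lambda^{-1/2}\prod[z_i]_2. \tag{3.2}$$

The first two factors of $m_\nu$ are smooth at scale $\kappa$ and can be expanded in Fourier series. Fix a point $(\xi^0,\xi'^0)$ of the support. After a rotation, and changing $\mu,\theta$ by bounded factors, it has $\eta=\mu e_1$ and $\zeta=\theta e_2$. On displacements $(\tau,\kappa X)$ in energy and frequency use the linear coordinates
$$y_0=\frac{2\mu(\tau-\kappa X_1)}{\kappa^2},\quad y_1=\frac{\tau-2\kappa\xi^0\cdot X}{\kappa^2},\quad y_2=\frac{\tau-2\kappa\xi'^0\cdot X}{\kappa^2},\quad y_3=X_3.$$
Then
$$X_1=\frac\kappa{2\mu}(y_2-y_1),\qquad X_2=\frac\kappa{2\theta}\Big(\frac{y_0}{2\mu}-y_1\Big)-\frac{2\xi_1^0-1}{2\theta}X_1$$
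are linear forms in $y$ with coefficients $O(c_0)$. The cone and the two paraboloids become
$$y_0=\frac{2\mu}{|\eta|+\eta_1}(X_2^2+y_3^2),\qquad y_i=X_1^2+X_2^2+y_3^2\quad(i=1,2).$$
Cut the $i$-th surface into unit *cells* in the two coordinates among $y_0,y_1,y_2$ other than $y_i$. Each cell is a small smooth perturbation of a translate of $y_i=y_3^2$. So Theorem 2.2 applies uniformly to any three cells.

The Jacobian of the change of variables is $\mathcal J\sim\kappa^7/(\mu^2\theta)$. The cells project to sets in $\mathbb R^3$ of measure $b_0\sim\mathcal J\mu/\kappa^2$ and $b_1,b_2\sim\mathcal J/\kappa^2$. Since $\mathcal J^{-1}(b_0b_1b_2)^{1/2}\sim\lambda^{-1/2}$, we obtain on three cells
$$\|z_0z_1z_2\|_{L^1}\lesssim\lambda^{-1/2}\prod[z_i]_2^q\big(b_i^{-1/2}\|z_i\|_{L^\infty}\big)^{1-q}\lesssim\lambda^{-1/2}\prod[z_i]_2. \tag{3.3}$$
The conditions $\eta=\xi-\xi'$ and $\Omega=\nu+O(L_*)$ fix the alternating sum of the three points $y$ up to $O(1)$. The interacting triples of cells are therefore indexed by $\mathbb Z^3$, and the $i$-th cell does not depend on the $i$-th index. The discrete Loomis–Whitney inequality gives (3.2).

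**Step 3. Summing the cubes.** Let $|\nu|\lesssim c_0\mu^2$. We use (2.3) and Cauchy–Schwarz.

- If $\theta\gtrsim\lambda$, there are $O(1)$ cubes for $\eta$.
- If $\mu\geqslant\frac14$ and $\theta\lesssim\mu$, then $\kappa\sim\theta$. The cubes of $\eta$ and $\xi$ determine each other up to $O(1)$ choices.
- If $\mu\leqslant\frac14$ and $\theta\leqslant1$, the cube of $\xi$, or that of $\xi'$, confines $\eta$ to a tube of radius $O(\kappa)$ and length $O(\min(\mu,\theta^2+\kappa))$. This tube meets $O(\mu^{-1/2})$ cubes.

Hence (3.2) holds without cubes, with the constant $A_0=\lambda^{-1/2}\mu_*^{-1/4}$.

Take free waves with nonnegative Fourier transforms, and let $h$ be $e^{-it\nu}$ times a positive definite cutoff tending to $1$. It follows that the form $\int\phi_\mu\phi_\theta\,\delta(\Omega-\nu)|\hat f_0\hat f_1\hat f_2|$ has norm $O(A_0)$.

Let $\Lambda_{\mu,\theta,K}$ be the piece with $|\Omega|\sim L=KL_*\leqslant c_0\mu^2$, where $K=1$ stands for $|\Omega|\lesssim L_*$. By Plancherel's theorem in time, its symbol has $\|m\|_i\lesssim A_0L^{1/2}$. Together with (2.5) and Lemma 2.4(b) this gives
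$$|\Lambda_{\mu,\theta,K}|\lesssim\min\big(A_0,\ (\lambda/\mu_*)^CK^{-1/2}\big)\prod[z_i]_2. \tag{3.4}$$

**Step 4. A refined bound.** Put $B=K\lambda/\mu_*$. By (2.3), $\Lambda_{\mu,\theta,K}$ splits into resonant triples $(\pi_i^\alpha)$ of scale $\min(\theta,1)$ and width $B^C$. The families $(\pi_0^\alpha)$ and $(\pi_1^\alpha)$ have overlap $B^C$, and each plate meets at most $B^C$ cubes and cells. Let $\langle z\rangle_\pi=|\pi|^{-1/2}\sup_t\|\hat z(t)\|_{L^1(\pi)}$. By (3.3), one triple contributes
$$\lesssim B^C\prod[1_{\pi_i}(D)z_i]_2^q\langle z_i\rangle_{\pi_i}^{1-q}.$$

The plates $\pi_2^\alpha$ may overlap heavily near the origin. However, the normalised indicator of each has inner product greater than $\varepsilon$ with at most $(B/\varepsilon)^C$ others. Suppose $N$ of them have $\langle f\rangle_\pi\geqslant s\|f\|_2$. Pairing $|\hat f|$ with their sum gives $N^2s^2\leqslant N(B/\varepsilon)^C+N^2\varepsilon$, so $N\lesssim(B/s)^C$. Thus $\langle w\rangle_{\pi_2^\alpha}$ lies in some $\ell^r$, $r<\infty$, with norm $\lesssim B^C[w]_2$.

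Since $\langle z\rangle_\pi\leqslant[1_\pi(D)z]_2$, we may lower the exponent $1-q$ of the first two factors as much as we wish. Hölder's inequality then gives
$$|\Lambda_{\mu,\theta,K}|\lesssim B^C\prod[z_i]_2^{1-\delta}\sup_\alpha\langle z_i\rangle_{\pi_i^\alpha}^\delta. \tag{3.5}$$
A $j$-atom of size one has $\langle f\rangle_\pi\leqslant\min(2^j/|\pi|,|\pi|/2^j)^{1/2}$.

**Step 5. Proof of (i) and (iii).** Fix $\mu$, $K$ and the size of $\lambda$. Apply Lemma 2.1 to (3.4) and (3.5), with $k=3$, $2^n=\theta^4$ and small $\varepsilon$. For some $r<1$ we obtain on $V^{p_0}$
$$\|(\Lambda_{\mu,\theta,K})_\theta\|_{\ell^r}\lesssim\mu_*^{-1/3}(K\lambda)^{-\delta}. \tag{3.6}$$
With Step 1 this proves (i).

For (iii), by (3.6) the pieces with large $K$ contribute at most $\varepsilon$. In the others, apply Hölder's inequality between $L^q$ and $L^\infty$ before cutting into cells. All multipliers used up to that point are smooth at the scale of the plate, modulo translations. So $\langle z_i\rangle_\pi$ in (3.5) can be replaced by $\theta^{-2}\|P_\pi z_i\|_{L^\infty}$. We interpolate this $\ell^\infty_\theta$ bound with (3.6).

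In the region of Step 1, Bernstein's and Strichartz' inequalities place the product in $L^r_{t,x}$ with $\frac1r=\frac1{p_0}+\frac14+\frac3{10}>1$. Its integral is thus $\lesssim\|z_i\|_{L^\infty}^{1-r}$, which is covered by the triples of scale $1$.

**Step 6. Proof of (ii).** By (i) we may assume $\mu\ll c_0$. We may then assume that $z$ and $w$ have frequencies at distance $\gtrsim c_0$ from the sonic sphere. The region $|\Omega|\geqslant c_0^2\mu$ contributes $O(\mu^{1/8})$ by the first bound in (3.1).

In the remaining region (2.3) gives $\theta\sim\lambda$ and $L_*\sim\mu^2$. By (3.2) and Lemma 2.4(a), the piece $|\Omega|\sim KL_*$ is $\lesssim(K\lambda)^{-1/2}\|P_\mu v\|_2[z]_2[w]_2$.

Repeat Step 4 with $B=K\lambda$. This time $\pi_1,\pi_2$ are cubes of side $\sim\mu$ near a point $\xi^\alpha$, and
$$\pi_0^\alpha=\{|\eta|\sim\mu,\ |2\xi^\alpha\cdot\omega-1|\lesssim K\mu\}.$$
These sets meet $B^C$ cells, and the cubes have bounded overlap. If $|\xi^\alpha-\xi^\beta|=D\mu$, then $|\pi_0^\alpha\cap\pi_0^\beta|\lesssim B^CD^{-1/2}|\pi_0^\alpha|$. This follows by applying, on circles around $\xi^\alpha$, the inequality
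$$|\{\varphi:|a+b\cos\varphi|\leqslant\varepsilon\}|\lesssim\big(\varepsilon/\max(|a|,|b|)\big)^{1/2}. \tag{3.7}$$
So (3.5) holds again. Apply Lemma 2.1 with $k=2$ and $2^n=\mu^3$ to the forms divided by $\|P_\mu v\|_2$. It bounds them in $\ell^2_\mu$ by $(K\lambda)^{-\delta}$, and Cauchy–Schwarz completes the proof. ∎

## 4. Multilinear estimates near the sonic sphere

Let $(\chi_j)$ be a finite smooth partition of unity on the unit tangent bundle of $S^2$, with small supports. We write $m_s$ as a sum of finitely many *classes*. The *high class* and the *low classes* are
$$\chi_s(\xi)\chi_s(\xi')\sum_{\mu\leqslant c_0}\phi_\mu(\eta)\Big(1-\chi\Big(\frac\Omega{c_0\mu^2}\Big)\Big),\qquad\chi_s(\xi)\chi_s(\xi')\sum_{\mu\leqslant c_0}\phi_\mu(\eta)\chi\Big(\frac\Omega{c_0\mu^2}\Big)\chi_j\Big(\omega,\frac\zeta{|\zeta|}\Big).$$
The factors $\chi_s$ are absorbed into the functions.

### 4.1. Orthogonality in time

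**Theorem 4.1.** *After decreasing $p_0>2$, the following holds for each class $m$. If $z_1,z_2$ are supported in $t\leqslant t_0$ and $z_3,z_4$ in $t\geqslant t_0$, then*
$$|\langle\mathcal W_m(z_1,z_2),\mathcal W_m(z_4,z_3)\rangle|\lesssim\prod\|z_i\|_{V^{p_0}}.$$

*Proof.* Only equal or neighbouring $\mu$ interact, and we take them equal to lighten the notation. Let $\mathcal W^\tau$ be $\mathcal W_m$ with an extra factor $e^{it\tau}$, and with $\Omega-\tau$ in place of $\Omega$ in the symbol.

With $R_0=(c_0\mu^2)^{-1}$, write $\delta(\tau)=\sum_{R\geqslant R_0}R\psi_R(R\tau)$, summed over dyadic $R$. Here $\psi_{R_0}$ is a bump, and for $R>R_0$ the function $\psi_R=\psi$ is a fixed bump of mean zero. For each $R$ we decompose further.

- Split the two vertices into pieces $|\Omega-\tau|\sim\sigma$ and $\sigma'$, where the smallest value $1/R$ stands for $\lesssim1/R$.
- For a low class and $R>R_0$, split them also into pieces $|\zeta|\sim\theta$ and $|\zeta'|\sim\theta'$.
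- Restrict $z_1,z_2$ and $z_3,z_4$ to intervals $J,J'$ of length $R$, on opposite sides of $t_0$.

A piece is then
$$\Gamma=\int R\psi_R(R\tau)\langle\mathcal W^\tau(z_1,z_2),\mathcal W'^\tau(z_4,z_3)\rangle\,d\tau.$$
Put $\rho=1/(R\mu)$. Let $H$ be the largest of $R\sigma$, $R\sigma'$ and, when defined, $(\theta^2/\rho)^{\pm1}$, $(\theta'^2/\rho)^{\pm1}$. We shall prove
$$|\Gamma|\lesssim H^{-\delta}\prod[z_i]_2 \tag{4.1}$$
and, for step waves made of radial $j_i$-atoms,
$$|\Gamma|\lesssim_N H^C\langle\operatorname{dist}(J,J')/R\rangle^{-N}\prod\min(2^{j_i}/\rho,\rho/2^{j_i})^\delta[z_i]_\infty. \tag{4.2}$$

These bounds suffice. Fix $H$ and the positions of $J,J'$ in units of $R$. For given $\mu,R$ there are $O(\log^C2H)$ pieces. The pieces with $R\mu^2\lesssim H$ have $O(\log2H)$ values of $\mu$ for each $\rho$, and Lemma 2.1 with $k=4$, $2^n=\rho$ sums them. In the other pieces, (2.3) puts all four frequencies at distance $\sim\mu$ from the sonic sphere. We apply the lemma for each $\mu$ and sum over these shells by Hölder's inequality. For small $\varepsilon$ the result is summable in $H,J,J'$.

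**Proof of (4.2).** Integration by parts in $\tau$ gives the decay in the distance. By symmetry and geometric means it is then enough to prove, at a fixed time,
$$R\|m(f,g)\|_2\lesssim H^C\min(2^j/\rho,\rho/2^j)^\delta\|g\|_2$$
for a radial $j$-atom $f$ of size one. Here $|\Omega|\lesssim H/R$ on $\operatorname{supp}m$, and either $|\zeta|^2\lesssim H\rho$ or $\mu\lesssim H\rho$. If $H\rho\gtrsim1$, then $R\leqslant\rho^{-2}\lesssim H^2$ and Young's inequality suffices. Otherwise, as in Lemma 2.4,
$$\|m(f,g)\|_2^2\lesssim\iint|\hat f(\xi_1)\hat g(\xi_3)|^2\,|F(\xi_1,\xi_3)|\,d\xi_1d\xi_3,$$
where $F$ is the set of $\eta$ for which both pairs lie in $\operatorname{supp}m$ and $\xi_3+\eta\in\operatorname{supp}\hat f$.

On $F$ we have $|\Sigma\cdot\omega-1|+||\eta|-2k\cdot\omega|\lesssim H\rho$, so $|F|\lesssim H^2R^{-2}$. This holds for any $f$, and proves (4.1) when $H\sim1$. Since $\partial_{|\eta|}|\xi_3+\eta|\sim1$, we also have $|F|\lesssim H^2R^{-2}2^j/\rho$.

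It remains to gain when $2^j\gg\rho$. If $|\zeta|^2\lesssim H\rho$, then $|\xi_1|+|\xi_3|=1+O(H\rho)$ by (2.3). If $\mu\lesssim H\rho$, we use (3.7) and $2k\cdot\Sigma=|\xi_1|^2-|\xi_3|^2$, which improve the bound for $|F|$ by a factor $\langle(|\xi_1|-|\xi_3|)/H\rho\rangle^{-1/2}$. In both cases the integral in $\xi_1$ gains $(H\rho2^{-j})^{1/2}$.

**Proof of (4.1) for the high class.** For $R=R_0$ use (2.5) and Lemma 2.4(a). For $R>R_0$, the cutoff in $\Omega-\tau$ averages the product of the profiles over time translations, and we may put $C_{\gtrsim\sigma}$ on one factor. The two products are then paired by a convolution kernel with
$$|\mathcal K(h,y)|\lesssim_N\mu^2R^{-1}\langle h/R\rangle^{-N}\langle\mu(|y|-|h|)\rangle^{-N}.$$
Here we used the dispersive bound for waves and $\hat\psi(0)=0$.

For $g$ of frequency $\lesssim1$ we claim, uniformly in $s$,
$$\int_{|h|\leqslant R}\|e^{ih\Delta}g\|^2_{L^2(|y|=|h|+s)}\,dh\lesssim R^{1/2}\|g\|_2^2. \tag{4.3}$$
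Use $TT^*$ on a time interval of length $\ll R'$ on which the radius is $\sim R'$. At time difference $|t|\geqslant1$ the kernel is $|t|^{-3/2}e^{i|y-y'|^2/4t}$ times a symbol, and it decays rapidly for $|y-y'|\gg|t|$. Lemma 2.3(a), on patches of diameter $|t|$, bounds the operator between the spheres by $|t|^{-1/2}$. Integrating in $t$ and summing over dyadic $R'$ gives (4.3).

In Cauchy–Schwarz, pair the high modulation factor of each vertex with the other factor of the opposite vertex. This gives
$$|\Gamma|\lesssim(\sigma\sigma')^{-1/2}\mu R^{-1/2}\prod[z_i]_2\lesssim H^{-1/2}\prod[z_i]_2.$$

**Proof of (4.1) for a low class.** Let $R>R_0$, $\theta\geqslant\theta'$ and $H_0=\theta^2/\rho$. Lemma 2.4(b) gives
$$|\Gamma|\lesssim(\mu\theta^2/\sigma)^{1/2}(\mu\theta'^2/\sigma')^{1/2}\prod[z_i]_2.$$
This suffices if $H_0\lesssim1$. Otherwise, by a geometric mean, it is enough to prove the bound $H_0^{-\delta}\log^4(2H)\prod[z_i]_2$.

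Write the profiles as $\int e^{-it\nu}f_i(\nu)\,d\nu$. By fact (ii) of section 2.3,
$$\iint_{|\nu_1-\nu_2|\lesssim\sigma}\|f_1(\nu_1)\|_2\|f_2(\nu_2)\|_2\,d\nu_1d\nu_2\lesssim\log^2(2H)[z_1]_2[z_2]_2.$$
Fix the $\nu_i$, $\Sigma$ and $r=|k|$. By (2.4), we need the bound $H_0^{-\delta}$ for the kernel
$$A(k,l)\,R\psi(R(\Phi+\nu)) \tag{4.4}$$
between the $L^2$ spaces of $\delta(|k|^2-r^2)dk$ and $\delta(|l|^2-r'^2)dl$. Here $|\nu|,|r^2-r'^2|\lesssim c_0\mu^2$, and $A$ is the product of the cutoffs in $\eta,\zeta,\zeta'$.

Put $s=k\cdot\omega$, $s'=l\cdot\omega$, $\beta=\Pi_\omega\Sigma=\zeta+\zeta'$ and $\gamma=\Pi_\omega k=\frac12(\zeta-\zeta')$. Both $s$ and $-s'$ equal $\frac12|\eta|(1+O(c_0))$. The cutoff $\chi_j$ gives $\zeta\cdot\zeta'\geqslant0$, so $|\gamma|\leqslant|\beta|\sim\theta$.

*Schur's test.* For fixed $k$, parametrise $l$ by $\omega$, in polar coordinates $(\vartheta,\varphi)$ around $\Sigma$. The measure is $\sim\mu\theta\,d\vartheta\,d\varphi$, and
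$$\partial_\vartheta\big((\Phi+\nu)/|\eta|\big)=-|\beta|+O(c_0|\gamma|).$$
So the integral of (4.4) in absolute value is bounded by the measure of the set of admissible $\varphi$. The same holds for fixed $l$.

Let $\varepsilon$ be a small negative power of $H_0$. If $\theta'\leqslant\varepsilon\theta$, this measure is $O(\varepsilon)$. Next suppose $r\geqslant\mu/(\varepsilon\theta)$. The angle $\vartheta$ varies by $O(\mu/\theta)$ and $r\lesssim\theta$, so $s=a_1+a_2\cos(\varphi-\varphi_0)+O(\mu)$ with $a_2\sim r\theta$. By (3.7) the measure is $O(\varepsilon^{1/2})$. In both cases we are done.

*The remaining case.* Restrict $\omega$ to a cap of radius $\varepsilon^3\theta$, centred at $e_1$ say. Write the spheres as graphs over $k^\perp,l^\perp\in e_1^\perp$. By orthogonality we may restrict these variables to discs of radius $\varepsilon^3\mu\theta$, on which $k_1\sim-l_1\sim\mu$. Divide them by $\mu\theta$. The kernel becomes $AH_0\psi(H_0\Psi)$, with $\Psi=(\Phi+\nu)/(\mu\theta^2)$.

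We have $|\Sigma_1-1|\lesssim\mu+\theta^2$, $|k^\perp|\lesssim\min(\theta,\mu/\varepsilon\theta)$ and
$$\Phi=(\Sigma_1-1)\eta_1+\Sigma^\perp\cdot\eta^\perp-|\eta^\perp|^2/(\eta_1+|\eta|).$$
So all derivatives of $A$ and $\Psi$ are bounded by powers of $1/\varepsilon$.

Let $b=\Sigma-\omega=\beta+a\omega$. Where $\Psi=0$ we have $a=-\nu/|\eta|=O(c_0\mu)$. Before rescaling, the quantity in Lemma 2.3(b) equals, up to sign,
$$\frac{\Pi_\omega(b\times k)\cdot\Pi_\omega(b\times l)}{|\eta|k_1l_1}=\frac{(a\gamma-s\beta)\cdot(a\gamma-s'\beta)}{|\eta|k_1l_1}\sim\frac{\theta^2}\mu.$$
After rescaling it has size one. The norm is therefore $O(\varepsilon^{-C}H_0^{-1/2})$. ∎

### 4.2. The first two iterates

A *vertex* is an operator $T(t)$ defined by $\langle T(t)z,w\rangle=\langle m(z,w),V(t)\rangle$, or the adjoint of such an operator. Here $m$ is a class and $V$ is a free wave of norm at most one.

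We call free waves *regular* if their data have Fourier transforms in $C_c^\infty$ which vanish near the origin (for $V$) or near the sonic sphere (for Schrödinger waves). Regular data are dense.

**Theorem 4.2.** *Let $f,g$ be regular free Schrödinger waves of norm one, and let the vertices $T_1,T_2$ have regular waves. With time integrals over the whole line,*
$$\|\mathcal W_m(f,g)\|_2\lesssim1,\qquad\Big|\iint_{s<t}\langle T_2(t)e^{i(t-s)\Delta}T_1(s)f(s),g(t)\rangle\,ds\,dt\Big|\lesssim1.$$

*Proof.* For fixed $\eta$, integration by parts in $\xi\cdot\omega$ bounds the time integral defining $\widehat{\mathcal W}_m$, absolutely, by $C_{f,g}/|\eta|$. So it converges in $L^2$. Its norm is estimated as in (2.6), with the extra factor $\delta(\Phi)$. This leaves $\int\delta(\Sigma\cdot\omega-1)\,d\omega\lesssim1$.

In the second integral, let $\xi_{i+1}=\xi_i+\eta_i$ for $i=1,2$, and put
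$$\Omega_i=|\xi_{i+1}|^2-|\xi_i|^2-\tau_i,\qquad \tau_i=\pm|\eta_i|,\qquad\omega_i=\eta_i/\tau_i.$$
For fixed $\xi_2$, the phase $\Omega_1$ has no critical point in $\eta_1$. Near $\zeta=0$ its radial derivative is nonzero, and the symbol is smooth in the radial direction. Hence $\|T_1(s)f(s)\|_2$ decays rapidly, and so does $\|T_2^*g\|_2$.

The time integrals produce $\delta(\Omega_1+\Omega_2)$ times a combination of $\delta(\Omega_1)$ and $\mathrm{p.v.}\,\Omega_1^{-1}$. The first term is bounded by the first part of the theorem. In the second, let $|\eta_i|\sim\mu_i$, truncate the principal value smoothly, and absorb the cutoffs in $\Omega_1$. This gives an odd kernel $\mathsf k(\Omega_1)$. We have $|\mathsf k(s)|+|s\mathsf k'(s)|\lesssim|s|^{-1}$, and $s\mathsf k(s)$ has bounded variation.

**Case I: $|\Omega_1|\gtrsim\mu_1\mu_2$.** Fix $\xi_2$ and $\Omega_1$. Each $\eta_i$ ranges over a surface with measure $\sim|\tau_i|\,d\tau_i\,d\varphi_i$, where $\varphi_i$ is an azimuth. Pair $\hat V_1\hat f$ with $\hat V_2\hat g$. The dyadic blocks have norm $O(\mu_1\mu_2/|\Omega_1|)$, and Schur's test sums them. Cauchy–Schwarz in $(\xi_2,\Omega_1)$ finishes this case.

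**Case II: $|\Omega_1|\ll\mu_1\mu_2$.** Pair $\hat V_1\hat g$ with $\hat V_2\hat f$ instead, and fix
$$P=\xi_1+\eta_2=\xi_3-\eta_1,\qquad e=|P|^2-|\xi_1|^2-\tau_2.$$
With $\parallel$ denoting the component along $P$,
$$\Omega_1=-e-2\eta_1\cdot\eta_2,\qquad2|P|\eta_1^\parallel=\tau_1-\tau_1^2-e,\qquad2|P|\eta_2^\parallel=\tau_2+\tau_2^2+e. \tag{4.5}$$
The measures are again $\sim|\tau_i|\,d\tau_i\,d\varphi_i$. It suffices to bound the operator between these two surfaces, uniformly in $P$ and $e$. By (2.3), both $\omega_i$ are close to $P/|P|$. So $|e|\sim\mu_1\mu_2$, and we need only consider one dyadic block.

Put $x=\eta_1^\parallel/\mu_1$ and $y=-e/(2\mu_1\eta_2^\parallel)$. Up to bounded factors of one variable, the operator acts on $L^2(dx\,d\varphi)$ with kernel
$$a\cdot\mathsf k\big((x-y+b\cos\varphi)/y\big),\qquad\varphi=\varphi_1-\varphi_2,\qquad b=\big(B_1(x)B_2(y)\big)^{1/2}.$$
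Here $|x|,|y|\sim1$, the kernel $\mathsf k$ has been rescaled, and $a$ is the product of the cutoffs $\chi_j$. Also $B_1=|\eta_1^\perp|^2/\mu_1^2$ and $B_2=|\eta_2^\perp/\eta_2^\parallel|^2$.

By (4.5), $B_i$ is a quadratic polynomial in $\tau_i/\mu_i$ with coefficients $O(c_0)$, times a smooth nonvanishing factor. Its derivatives are therefore $O(c_0)$. Moreover $|B_i'/B_i|\lesssim1/d$, where $d$ is the distance to a set of $O(1)$ points containing the ends of the domains.

The two vectors $\zeta$ are $\Pi_{\omega_1}(P-\eta_2)$ and $\Pi_{\omega_2}(P+\eta_1)$. Split each into the projections of the parts parallel and orthogonal to $P$. The lines of these two projections make an angle $\gtrsim|\sin\varphi|$. Hence
$$|\partial_{\varphi_2}a|\lesssim|\sin\varphi|^{-1},\qquad|\partial_ya|\lesssim|\sin\varphi|^{-1}d(y)^{-1}. \tag{4.6}$$

*The region $|x-y|\geqslant2b$.* Fix the azimuths. Where $|x-y|\gtrsim d(x)$, the kernel is $O((d(x)+d(y))^{-1})$ and Hilbert's inequality applies. Elsewhere $b\sim b(x,x)$, and we freeze $a$, $b$ and the denominator at $y=x$. The main term is bounded by the maximal Hilbert transform. The errors are
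$$O\big(1+b|x-y|^{-2}+(|\sin\varphi|\,d(x)|x-y|)^{-1/2}\big),$$
and they are controlled by the maximal function. The norm is $O(|\sin\varphi|^{-1/2})$, which is integrable in $\varphi$.

*The region $|x-y|\leqslant2b$.* Fix $x,y$ and put $t=(y-x)/b$. The operator on the circle has norm $\lesssim N(x,y)=b^{-1}|1-t^2|^{-1/2}$. Indeed, near a root $\varphi_0$ of $\cos\varphi=t$, at distances $\ll|\sin\varphi_0|$, we linearise and use (4.6) and the truncated Hilbert transform. Elsewhere we integrate the absolute value.

It remains to bound the positive kernel $N$. Since $\partial_xb\,\partial_yb=\frac14B_1'B_2'$ is small, by symmetry we may restrict to $|\partial_xb|\leqslant\frac14$. There $dx/b\sim|dt|$, with bounded multiplicity, so $\int N|1-t^2|^{-3/8}dx\lesssim1$.

For fixed $x$, the functions $(x-y)^2-4b^2$ and $(x-y)^2-b^2$ have second derivative at least $1$ in $y$. So $y$ ranges over an interval $[y_-,y_+]$ on which $b^2\gtrsim(y-y_-)(y_+-y)$. Therefore
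$$\int N|1-t^2|^{3/8}dy\leqslant\Big(\int b^{-3/2}dy\Big)^{1/2}\Big(\int|(x-y)^2-b^2|^{-1/4}dy\Big)^{1/2}\lesssim1.$$
Cauchy–Schwarz completes the proof. ∎

### 4.3. The solution space

Fix $p\in(2,p_0)$. For a continuous Schrödinger function $z$ put
$$|z|_J=\|z\|_{L^\infty(J;L^2)}+\sup\big(\|\mathcal W_m(1_{J'}z,g)\|_2+\|\mathcal W_m(g,1_{J'}z)\|_2\big).$$
The supremum is over classes $m$, intervals $J'\subset J$ and free $g$ of norm one. Let $z^s$ be the free wave which equals $z$ at time $s$. Taking the supremum over finite increasing sequences in $I$, define
$$\|z\|_{X(I)}=\|z\|_{L^\infty(I;L^2)}+\sup\Big(\sum_k|z-z^{t_k}|^p_{[t_k,t_{k+1}]}\Big)^{1/p}.$$
Then $X$ is a Banach space contained in $V^p$.

A *test wave* is a free $g$ of norm one, or a function $w(s)=\int_{J\cap(s,\infty)}e^{i(s-t)\Delta}T(t)g(t)\,dt$ with a vertex $T$. Let $\mathcal I_S$ and $\mathcal I_W$ be the Duhamel operators of (2.1). By Fubini's theorem, each term $|z-z^{t_k}|_{J_k}$ for $z=\mathcal I_SF$ is bounded by the supremum of $|\int_{J'}\langle F,w\rangle dt|$ over $J'\subset J_k$ and test waves $w$. Consequently $\|\mathcal I_SF\|_X\lesssim1$ provided that, for some $\alpha<1/p'$,
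$$\Big|\sum_{k\leqslant N}\int_{J_k}\langle F,w_k\rangle\,dt\Big|\lesssim N^\alpha \tag{4.7}$$
for all $N$, all disjoint intervals $J_k$ and all test waves $w_k$.

**Theorem 4.3.** *For each class, $\|\mathcal W_m(1_Jz,w)\|_2\lesssim\|z\|_X\|w\|_X$. Test waves are bounded in $X$.*

*Proof.* We first draw two consequences of Theorem 4.1. Let $z,z_k,w_k$ be bounded in $V^p$ and let $J_1,\dots,J_N$ be disjoint. Halving the list of intervals repeatedly gives
$$\Big\|\sum\mathcal W_m(1_{J_k}z,w_k)\Big\|^2\leqslant\sum\|\mathcal W_m(1_{J_k}z,w_k)\|^2+CN. \tag{4.8}$$
The same holds with the arguments exchanged. It also holds with $z_k$ in place of $z$, if $CN$ is replaced by $CN^{4/p}$.

Secondly, for $z,w$ bounded in $V^p$ and $J\subset[-T,T]$,
$$\|\mathcal W_m(1_Jz,w)\|^2=\langle\mathcal W_m(1_Jz,w),\mathcal W_m(1_{[-T,T]}z,w)\rangle+O(1). \tag{4.9}$$
So a bound for the weak limit as $T\to\infty$ gives a bound on every interval. With Theorem 4.2 and density, this proves the first assertion for free $z,w$.

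Now let $z,w$ have norm one in $X$. Let $\varpi(J)$ be the sum of the $p$-th powers of the suprema in their $X(J)$ norms. This function is superadditive, and lower semicontinuous in the endpoints. So $J$ can be split into two parts with $\varpi\leqslant\frac12\varpi(J)$. Iterate, and let $\Gamma_n$ be the maximum of $\|\mathcal W_m(1_{[s,t]}(z-z^s),w-w^s)\|$ over the intervals of generation $n$.

By Theorem 4.1, the inner product of the two halves is $O(2^{-4n/p})$. Moving the base point of the second half produces terms with a free factor, which are $O(2^{-2n/p})$. Hence
$$\Gamma_n\leqslant\sqrt2\,\Gamma_{n+1}+C2^{-2n/p}.$$
Trivially $\Gamma_n\lesssim|J|2^{-2n/p}$. Since $p<4$ we get $\Gamma_0\lesssim1$, and the first assertion follows.

For a test wave $w$, (4.8) bounds the sum of any $N$ disjoint increments of the profile by $CN^{1/2}$. Thus $\|w\|_{V^p}\lesssim1$. Take regular data and $J=\mathbb R$ in the definition of $w$. Then $w\in V^1$, so $\mathcal W_m(1_{[-T,T]}f,w)$ stays bounded as $T\to\infty$. By Theorem 4.2 its weak limit has norm $O(1)$. By (4.9),
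$$\|\mathcal W_m(1_{J'}f,w)\|+\|\mathcal W_m(w,1_{J'}f)\|\lesssim1.$$
On its interval $J$ a general regular test wave differs from such a $w$ by a free wave, and it is free on either side. So by density the bound holds for all test waves and free $f$. Now (4.8) gives (4.7) with $\alpha=\frac12$ for $F=1_JTf$. This is the second assertion. ∎

## 5. Duhamel estimates

Put $\|u\|_S=\|u\|_X+\|\nabla u\|_X$. Let $W$ be the space $V^p$ of waves, with $L^2$ replaced by $L^2\cap\dot H^{-1/2}$. Write $\mathcal L_vu=\mathcal I_S[(\operatorname{Re}v)u]$ and
$$\gamma_v(I)=\sup\Big\{\Big|\int_J\langle(\operatorname{Re}v)z,w\rangle\,dt\Big|:J\subset I,\ \|z\|_X,\|w\|_X\leqslant1\Big\}.$$

**Theorem 5.1.** *On any interval the following hold.*

**(i)** *$\|\mathcal L_vu\|_S\lesssim\|v\|_W\|u\|_S$, and $\|\mathcal L_Vu\|_S\lesssim\|V\|_2\|u\|_S$ for free $V$.*

**(ii)** *$\|P_\mu\mathcal I_W[|\nabla|(u\bar u')]\|_{V^2(L^2\cap\dot H^{-1/2})}\lesssim\min(\mu,\mu^{-1})^\delta\|u\|_S\|u'\|_S$.*

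**(iii)** *For free $V$ and disjoint intervals, $\sum_{k\leqslant N}\gamma_V(I_k)\lesssim N^{2/p}\|V\|_2$.*

**(iv)** *If $V$ is free and $\|V\|_2\leqslant A$, then $1-\mathcal L_V$ has an inverse on $S$ of norm at most $C(A)$.*

*Proof.* Part (ii) is dual to Theorem 3.1(i). For $\mu\geqslant1$ one factor has frequency $\gtrsim\mu$ and absorbs the derivative.

For (i) we verify (4.7). The bound on $X$ follows from Theorem 3.1(i) if $v\in W$. For free $V$ it follows, with $\alpha=\frac12$, from Theorem 3.1(ii), Theorem 4.3 and (4.8). The same results give (iii).

To pass to $S$ it remains to show
$$\|\mathcal I_S[u\,\nabla P_\mu\operatorname{Re}v]\|_X\lesssim\min(\mu,\mu^{-1})^\delta\|v\|_{V^p}\|u\|_S. \tag{5.1}$$
Theorem 3.1(i) covers everything except the pieces of $u$ with $\langle\xi\rangle\sim\lambda\ll\mu$. There $|\Omega|\sim\mu^2$, and at frequency $\mu$ the sum of the test waves is a step wave. Let $v$, $u$ and the test function be step waves of height one with $N_0,N_1,N_2$ steps. By (3.1), each of the three terms in fact (iv) of section 2.3 is $O((N_0N_1N_2)^{3/8})$.

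If $v$ or $u$ has high modulation, localise all frequencies to cubes of side $\lambda$. The other two factors have relative velocity $\sim\mu$, so $\|m\|_i\lesssim\lambda\mu^{-1/2}$. By (2.5) the term is $O(\lambda\mu^{-3/2}(N_0N_1N_2)^{1/2})$.

If the test function has high modulation, we use $L^\infty L^2\times L^pL^\infty\times L^{p'}L^2$ and get $O(\lambda\mu^{-2/p'}N_1^{1/p}N_2^{1/p'})$.

In both cases a geometric mean with the first bound gives $\lambda\mu^{-1-\delta}(N_0N_1)^{1/p-\delta}N_2^{1/p'-\delta}$. This proves (5.1).

For (iv), fix $\varepsilon>0$. By (iii) there are at most $C(A,\varepsilon)$ disjoint compact intervals with $\gamma_V>\varepsilon$. Hence as many points meet all such intervals. On each complementary interval, the terms in the $X$ norm of $\mathcal L_Vz$ are $O(\varepsilon)$ in $\ell^\infty$ and $O(A)$ in weak $\ell^2$. So $\mathcal L_V$ has norm at most $\frac14$ on $X$ if $\varepsilon$ is small.

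By (5.1) and Theorem 3.1(i), $\|\mathcal I_S[u\nabla\operatorname{Re}V]\|_X\leqslant\frac14\|u\|_S+C(A)\|u\|_X$. Thus $\mathcal L_V$ is a contraction for the norm $\|u\|_X+c\|\nabla u\|_X$, with $c=c(A)$ small. We solve on these intervals in succession. ∎

Let $(u,v)$ solve (2.1) with energy norm at most $A$. On an interval $I$ starting at $s$, write $v=V+v_1$, where $V$ is free and $v_1(s)=0$.

By (ii) and Bernstein's inequality, $\|v_1\|_{W(I)}\lesssim|I|^\delta\|u\|_S^2$. So a contraction argument and uniqueness show that $(u,v_1)\in S\times W$ on intervals of length $c(A)$, and hence on all compact intervals. They also show that $\|v_1\|_{W([s,t])}$ is continuous in $t$. By (i) and (iv) there is $\varepsilon_1(A)>0$ such that
$$\|v_1\|_{W(I)}\leqslant\varepsilon_1\quad\Longrightarrow\quad\|u\|_{S(I)}\leqslant C(A). \tag{5.2}$$

## 6. The collinear resonant system

Fix $\mu>0$, and put
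$$k_j=(-1)^j\big(\tfrac{1-\mu}2-j\big),\qquad s_j=(-1)^j,\qquad\mu_j=|\mu+2j|.$$
The index $j$ runs over $\mathbb Z$, or over $j>j_0$ if $\mu_{j_0}=0$. The $j$-th *link* joins the modes $j$ and $j+1$. Call them $j^\pm$, so that $k_{j^\pm}=s_j(1\pm\mu_j)/2$. With $x=(x_1,x')$, consider
$$\begin{aligned}(i\partial_t+2ik_l\partial_1+\Delta')u_l&=\tfrac12\sum_{j^+=l}v_ju_{j^-}+\tfrac12\sum_{j^-=l}\bar v_ju_{j^+},\\ \big(i\partial_t+is_j\partial_1+\tfrac1{2\mu_j}\Delta'\big)v_j&=\mu_ju_{j^+}\bar u_{j^-}.\end{aligned} \tag{6.1}$$
It conserves $\|U\|^2=\sum(1+k_j^2)\|u_j\|_2^2+\frac12\sum\|v_j\|_2^2$. Profiles and the spaces $V^p$ now refer to this norm and to the linear part of (6.1). Constants may depend on $\mu$ and $\|U\|$.

**Theorem 6.1.** *For all data of finite norm, (6.1) has a global solution in $V^2(\mathbb R)$ which conserves the norm. Any weakly continuous solution which is locally in $V^p$ coincides with it.*

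*Proof.* **Step 1. Local theory.** For a component with velocity $c$ in the direction $x_1$, use the coordinates $(t,\beta,x')$, where $\beta=x_1-ct$. Put $Z=L^2_\beta L^4_{t,x'}$ and $N=L^2_\beta L^1_tL^2_{x'}$. By the two dimensional Strichartz estimate, $\|u_j\|_Z$ and $\mu_j^{-1/4}\|v_j\|_Z$ are bounded by the data and the $N$ norm of the source. So is the $L^2_\beta$ norm of the total variation of the profile, and hence the $V^2$ norm.

For three velocities $c,c',c''$,
$$\|yy'\|_{N_c}\lesssim|c-c'|^{-1/4}|c-c''|^{-1/4}\|y\|_{Z_{c'}}\|y'\|_{Z_{c''}}.$$
Indeed, with the time exponents $(2,\infty)$ or $(\infty,2)$ in place of $(4,4)$, the corresponding estimate follows from duality, Cauchy–Schwarz and a change of variables. We interpolate.

The velocities in the $j$-th link differ by at least $\mu_j$. So in the norms weighted as in $\|U\|$, this link has bilinear norm $O(\langle j\rangle^{-1/4})$. This gives local existence, conservation, and continuation as long as the weighted $Z$ norm is finite.

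By a continuity argument there are $J_1$ and $\varepsilon$ with the following property. If the components with $|j|\leqslant J_1$ have $Z$ norms at most $\varepsilon$ on an interval, then all the weighted norms are $O(1)$ there. Take $\mathcal N$ consecutive intervals on each of which the largest of these $Z$ norms equals $\varepsilon$. It suffices to bound $\mathcal N$.

**Step 2. The functional.** Let $J$ be large, $\ell=\log J$ and $K=\ell^{3/4}$. Keep the modes $|j|\leqslant J$ and the links between them. In this step, $\|\cdot\|_r$ is the norm of $L^r_{x'}$.

Index the densities $\langle j\rangle\|u_j\|_2^2$ and $\|v_j\|_2^2$ by $a$. They satisfy $(\partial_t+c_a\partial_1)\varrho_a=f_a$. Apart from the boundary links,
$$\sum|f_a|\lesssim\sum\langle j\rangle T_j,\qquad T_j=\|v_j\|_4\big(\|u_j\|_4\|u_{j+1}\|_2+\|u_j\|_2\|u_{j+1}\|_4\big).$$
By Step 1, the boundary links contribute $O(\mathcal N/J)$ in $L^1_{t,x_1}$. Put $\mathcal R=1+\mathcal N/J$. Define
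$$G=\exp\Big(-K\int_{x_1}^\infty\sum\varrho_a\Big),\qquad w_a=\operatorname{sgn}(c_a-1)+\operatorname{sgn}(c_a+1)+\ell^{-1}\operatorname{arsinh}c_a.$$
Then $e^{-CK}\leqslant G\leqslant1$, $|w_a|\lesssim1$, and
$$(\partial_t+c_a\partial_1)G=KG\sum_b\Big((c_a-c_b)\varrho_b-\int_{x_1}^\infty f_b\Big). \tag{6.2}$$
Since $KG\sum\varrho_a=\partial_1G$, the last term, integrated against $\sum\varrho_a$, is at most $\int G\sum|f_b|$.

Let $\mathcal Q=\sum_{a,b}(w_a-w_b)(c_a-c_b)\varrho_a\varrho_b$. All its terms are nonnegative. Within a link $|w_a-w_b|\geqslant1$, so
$$\mathcal Q\gtrsim\sum\Big(\langle j\rangle^3\|u_j\|_2^2\|u_{j+1}\|_2^2+\langle j\rangle^2\|v_j\|_2^2\big(\|u_j\|_2^2+\|u_{j+1}\|_2^2\big)\Big).$$
With integrals in $(t,x_1)$, put
$$Y=\int G\mathcal Q,\quad F=\int G\sum\langle j\rangle T_j,\quad X_1=\int G\sum\frac{\|u_j\|_4^4}{\|u_j\|_2^2},\quad X_2=\int G\sum\frac{\|v_j\|_4^4}{\mu_j\|v_j\|_2^2}.$$
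Differentiating $\int G\sum w_a\varrho_a\,dx_1$ in time gives the first of the following inequalities, and Hölder's inequality gives the second:
$$KY\lesssim\mathcal R+F,\qquad F\lesssim(X_1X_2)^{1/4}Y^{1/2}. \tag{6.3}$$

If $(i\partial_t+\kappa\Delta')y=f$ along a characteristic, then
$$\kappa\int G\frac{\|y\|_4^4}{\|y\|_2^2}\,dt\lesssim(G\|y\|_2^2)(t_0)+\int\big(|\dot G|\|y\|_2^2+G\|f\|_2\|y\|_2\big)\,dt. \tag{6.4}$$
To see this, put $\tilde y=G\|y\|_2\,y$. The integrand on the left is $\|\tilde y\|_4^4/\|\tilde y\|_2^3$, and the right side bounds the supremum and the total variation of the profile of $\tilde y$. Split $\{\tilde y\neq0\}$ into intervals on which the variation is a small fixed multiple of $\|\tilde y\|_2$, and apply the Strichartz estimate on each.

Suppose $c_a\neq c_b$. Then $|w_a-w_b|\gtrsim(\ell\langle j\rangle)^{-1}$ if $a$ refers to $u_j$, and $|w_a-w_b|\geqslant1$ if $a$ refers to $v_j$. So (6.2) and (6.4) give
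$$X_1\lesssim\mathcal R+K\ell Y+F,\qquad X_2\lesssim\mathcal R+KY+F+(X_1Y)^{1/2}.$$
The last term bounds $\int G\sum\mu_j\|u_j\|_4\|u_{j+1}\|_4\|v_j\|_2$.

Let $Y_1=Y+\mathcal R$. With the second inequality in (6.3) we find, in turn,
$$X_1+X_2\lesssim K\ell Y_1,\qquad F+X_2\lesssim(K\ell)^{1/2}Y_1,\qquad F\lesssim(K\ell)^{3/8}Y_1.$$
Since $(K\ell)^{3/8}=K^{7/8}$, the first inequality in (6.3) gives $Y\lesssim\mathcal R$ for large $J$.

On each of the $\mathcal N$ intervals, some component $y$ with $|j|\leqslant J_1$ satisfies $\varepsilon^4=\|y\|_Z^4\lesssim\int\|y\|_4^4/\|y\|_2^2$. Hence
$$\mathcal N\lesssim e^{CK}(X_1+X_2)\lesssim e^{CK}K\ell\,(1+\mathcal N/J).$$
As $e^{CK}K\ell=o(J)$, this bounds $\mathcal N$.

**Step 3. Uniqueness.** Apply Theorem 3.1(i) to step waves which concentrate on a resonant triple, and let the scale tend to zero. This gives the same estimate for each link, with the norms $[\cdot]_{p_0}$. Hölder's inequality sums it over the links. So the Duhamel term of (6.1) is a bounded bilinear map on $V^{p_1}$ for $p<p_1<p_0$.

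A weakly continuous function in $V^p$ is continuous. On a short interval it is therefore close in $V^{p_1}$ to a free solution with finitely many smooth components. The contribution of this free solution is bounded by the length of the interval. Hence the difference of two solutions with the same data vanishes. ∎

## 7. Proof of Theorem 1.2

Constants may depend on the bound $A$. Divide $[0,\infty)$ into consecutive intervals on which $\|v_1\|_W=\varepsilon_1$, restarting $v_1$ on each. If this process stops, then (5.2) holds on a half line, the profiles converge, and the solution scatters. We assume that there are infinitely many intervals. On any fixed number of them, $(u,v)$ is bounded in $S\times V^p$.

**Step 1. Smallness in $L^4$ persists.** Let $T_n\to\infty$ with $\|u(T_n)\|_4\to0$, and fix $N$. We claim that $\|u\|_4\to0$ uniformly from $T_n$ to the end of the next $N$ intervals.

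Otherwise there are $(t_n,x_n)$ such that $u(t_n+t,x_n+x)$ has a weak limit $\tilde u$ with $\tilde u(0)\neq0$. The limit solves a Schrödinger equation with a real potential in $L^\infty L^2$, so it conserves mass. If $t_n-T_n$ is bounded along a subsequence, $\tilde u$ vanishes at some time, which is impossible.

So $t_n-T_n\to\infty$ and $\tilde u\in V^p((-\infty,0])$. In particular its profile converges strongly at $-\infty$. Since $(\operatorname{Re}v)u$ is bounded in $L^1$, Duhamel's formula from time $0$ and the dispersive estimate give $\|e^{iL\Delta}\tilde u(-L)\|_\infty\lesssim L^{-1/2}$. So the profile tends to zero, again a contradiction.

Thus for every $n$ there is a run of $3n$ consecutive intervals on which $\|u\|_4\leqslant1/n$.

**Step 2. Removing the low frequencies.** On a block of $\ell$ consecutive intervals, Theorems 5.1(iii) and 3.1(i) give
$$\sum_I\gamma_{P_{\leqslant\mu}v}(I)\lesssim\ell^{2/p}+\ell^2\mu^{1/6}.$$
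Take $\ell\sim\mu^{-1/12}$. For $1/n\leqslant\mu\leqslant1$, the average of $\gamma_{P_{\leqslant\mu}v}$ over the run is then $O(\mu^{2\delta})$. Averaging over the starting point, we find consecutive intervals $I_0^n,\dots,I_n^n$ in the run such that
$$\gamma_{P_{\leqslant\mu}v}(I_m^n)\lesssim2^m\mu^\delta\qquad(1/n\leqslant\mu\leqslant1,\ \mu\text{ dyadic}). \tag{7.1}$$

**Step 3. Concentration.** Fix $m$. By Theorem 5.1(ii) and interpolation between $V^2$ and $L^\infty$, there are a frequency $\mu\sim1$ and a subinterval of $I_m^n$ on which the profile of $P_\mu v$ changes by $\gtrsim1$ in $L^2$.

Pair Duhamel's formula with the free evolution of this increment. High frequencies of $u$ are negligible by the $H^1$ bound, so Theorem 3.1(iii) applies. It gives a plate of scale $\theta_n$ centred at $\mu_n\omega_n$, with $\mu_n\sim1$, and a point $(t_n,x_n)\in I_m^n\times\mathbb R^3$. The increment has inner product at least $\varepsilon_2(A)>0$ with the normalised wave packet which lives on this plate and focuses at this point.

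We have $\theta_n\to0$. Otherwise the Duhamel integral against the packet would be small: near $t_n$ because $\|u\|_4\to0$, and far from $t_n$ by Theorem 3.1(iii) and dispersion.

**Step 4. The limit system.** Pass to a subsequence with $\mu_n\to\mu$, and rotate $\omega_n$ to $e_1$. Let $k_j^n,\mu_j^n$ be the parameters of section 6 for $\mu_n$, with the index set of $\mu$. Define
$$u_j^n(t,x)=\theta_n^{-2}e^{-i(k_j^nx_1-(k_j^n)^2t)/\theta_n^2}\,u\big(t_n+\theta_n^{-2}t,\ x_n+(\theta_n^{-2}x_1,\theta_n^{-1}x')\big).$$
Define $v_j^n$ likewise, with the phase $\mu_j^n(s_jx_1-t)$. The rescaled free flows converge strongly to those of (6.1), and different modes are asymptotically orthogonal. By Helly's theorem we may assume that these functions converge weakly at every time in the limit of the rescaled intervals $I_0^n,I_1^n,\dots$. The limit $U^m$ is in $V^p$ on any finite number of them.

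We claim that $U^m$ solves (6.1). Test the equation for $u_j^n$ against a free wave whose data have Fourier transform in $C_c^\infty$. Very low and very high frequencies of $v$ are negligible, by (7.1) and Theorem 3.1(i). To the rest we apply Theorem 3.1(iii).

A resonant triple matters there only if its plate overlaps substantially with that of the test function. Its scale is then $\sim\theta_n$ and its normal is $\pm e_1+O(\theta_n)$. Hence $\pi_0$ lies in a bounded dilate of the plate of one of the links at $j$. So, with an error that vanishes as $B\to\infty$, we may restrict $v$ to the $B$-dilates of these plates.

All three rescaled frequencies are now bounded, and the phases cancel exactly. Weak convergence at bounded frequency is locally uniform in $x$, so we can pass to the limit and then let $B\to\infty$. The equation for $v_j^n$ is treated in the same way.

Theorem 3.1(iii) and dispersion in $x'$ show also that rescaled times $|t|\geqslant L$ contribute $o(1)$ as $L\to\infty$, on any fixed number of intervals. So the profiles converge weakly along every sequence of times in such a range. This includes sequences whose rescaled limit is $\pm\infty$.

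By Theorem 6.1, $U^m$ is the restriction of a global solution in $V^2$. By Step 3, the profile of its wave part changes by at least $\varepsilon_2$ within the $m$-th interval. Hence $\|U^m\|\gtrsim\varepsilon_2$. By conservation, the weak limits of the profiles at the left end of $I_0^n$, taken in the modes of $U^m$, have norm $\gtrsim\varepsilon_2$.

**Step 5. Conclusion.** Carry this out for all $m$ along a diagonal subsequence. Call $m$ and $m'$ equivalent if the following hold:

- their scales are comparable, and their normals agree up to sign and $O(\theta_n)$;
- their sets of frequencies agree up to $O(\theta_n^2)$ in the normal direction;
- their centres stay at bounded distance in the rescaled variables.

One mode determines all the others. So if $m$ and $m'$ are not equivalent, then for any two of their modes either the plates have vanishing relative overlap, or the centres diverge. In both cases the modes are asymptotically orthogonal.

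By Bessel's inequality at the left end of $I_0^n$, there are only finitely many equivalence classes. Let $m$ belong to an infinite one. For $m'$ equivalent to $m$, the transition maps between corresponding modes converge strongly to unitary maps along a subsequence. So the profile of $U^m$ changes by $\gtrsim\varepsilon_2$ on infinitely many disjoint intervals. This contradicts $U^m\in V^2$. ∎

## 8. Proof of Theorem 1.1

Write $\rho=|u|^2$ and $\operatorname{Im}v=|\nabla|\psi$ with $\psi\in\dot H^1$. Then $\partial_tn=-\Delta\psi$ and $\partial_t\psi=-n-\rho$.

### 8.1. A variational inequality

**Lemma 8.1.** *If (1.3) holds and $c\in\mathbb R^3$, $|c|\leqslant1$, then*
$$\mathcal V:=2\|\nabla|u|\|_2^2+2\int n\rho+\tfrac12\|v\|_2^2-\int n\,c\cdot\nabla\psi\ \geqslant\ \tfrac23\Big(1-\frac{ME}{m_Q^2}\Big)\|\nabla|u|\|_2^2.$$

*Proof.* By linearity in $c$ and rotation we may take $c=e_1$. We may also assume $u\geqslant0$, $u\neq0$. By the scaling $(u,n,\psi)\mapsto(\lambda u,\lambda^2n,\lambda\psi)(\lambda x)$ we may take $M=m_Q$. Write
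$$\|\partial_1u\|_2^2=m_Q\alpha^2,\qquad\|\nabla'u\|_2^2=2m_Q\beta^2,\qquad3y^2=\alpha^2+2\beta^2,$$
so that $0<y<1$. Rescaling $x_1$ in (2.2) gives $\|\rho\|_2^2\leqslant4m_Q\alpha\beta^2$. We claim that
$$\Big|\int\rho\,\partial_1\psi\Big|^2\leqslant4m_Q\alpha^2\beta\,\|\partial_1\psi\|_2\|\nabla'\psi\|_2. \tag{8.1}$$

On the line, the Hilbert transform satisfies $\int\rho(\mathcal H\rho)^2=\frac13\int\rho^3$. Also $\|u\|_6^6\leqslant\frac4{\pi^2}\|u\|_2^4\|u'\|_2^2$ by [25]. Hence
$$\||D|^{1/2}\rho\|_2^2\leqslant2\|u'\|_2\|u\mathcal H\rho\|_2\leqslant C_1\|u\|_2^2\|u'\|_2^2,\qquad C_1=\frac4{\sqrt3\,\pi}.$$
In the plane, Beckner's inequality [1] gives $\|g\|_4^4\leqslant\frac{16}{27}(2\pi)^{-2}\|\hat g\|_{4/3}^4$ for the unitary Fourier transform. Hölder's inequality with the weight $1+|\xi|^2$ and scaling give $\|\hat g\|_{4/3}^2\leqslant2\sqrt\pi\|g\|_2\|\nabla g\|_2$. This yields the known bound
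$$\|g\|_4^4\leqslant C_2\|g\|_2^2\|\nabla g\|_2^2,\qquad C_2=\frac{16}{27\pi}.$$
Apply it to $g=\|u\|_{L^2_{x_1}}$ and to the Fourier transform of $\psi$ in $x_1$. By Hölder's and Minkowski's inequalities,
$$\begin{aligned}\Big|\int\rho\,\partial_1\psi\Big|^2&\leqslant\||D_1|^{1/2}\psi\|^2_{L^4_{x'}L^2_{x_1}}\,C_1\|g\|_4^2\,\|\partial_1u\|_2^2\\&\leqslant\sqrt2\,C_1C_2m_Q^2\alpha^2\beta\,\|\partial_1\psi\|_2\|\nabla'\psi\|_2.\end{aligned}$$
Testing (2.2) on $e^{-|x|}$ gives $m_Q\leqslant32\pi/(3\sqrt3)$. So $C_1C_2m_Q\leqslant\frac{2048}{243\pi}<2\sqrt2$, and (8.1) follows.

Put $s=\frac{2y}{1+y^2}$, $\sigma=\frac{1-y^2}{1+y^2}$ and $n'=n-\sigma\partial_1\psi$. Note that $s^2+\sigma^2=1$. Then
$$\begin{aligned}\tfrac{1-y^2}2\mathcal V+y^2E&=3m_Qy^2+\int n'\rho+\sigma\int\rho\,\partial_1\psi+\frac y{2s}\big(\|n'\|_2^2+s^2\|\partial_1\psi\|_2^2+\|\nabla'\psi\|_2^2\big)\\&\geqslant3m_Qy^2-\frac{m_Q}y\big(2s\alpha\beta^2+(1-s^2)\alpha^2\beta\big).\end{aligned}$$
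The last bracket is at most $\beta(\alpha^2+\beta^2)=\beta(3y^2-\beta^2)\leqslant2y^3$. Hence $\mathcal V\geqslant2y^2(m_Q-E)$. ∎

### 8.2. A solution which is compact on average

Assume (1.3). By Theorem 1.2 and time reversal, it suffices to exclude $\liminf_{t\to\infty}\|u(t)\|_4>0$. Suppose that this holds.

Let $\mathcal K$ be the weak closure of all space and time translates of the solution. It is compact and metrisable. By uniqueness of weak solutions, the flow acts continuously on it. Its elements satisfy (1.3): the energy splits along weakly convergent sequences, and by (2.2) the remainder has asymptotically nonnegative energy.

Let $f=\int e^{-\pi|x|^2}\rho$, a continuous function on $\mathcal K$. Push the measure $T^{-1}dt\,dx$ on $[0,T]\times\mathbb R^3$ forward by $(t,x)\mapsto(u,v)(t,x+\cdot)$. The integral of $f$ is then $M$. Along a sequence $T\to\infty$ these measures converge vaguely on $\{f>0\}$ to a measure $\mathbb P$, which is invariant under translations and the flow. It is nonzero, because at each time $f\gtrsim1$ on a set of $x$ of measure $\gtrsim1$.

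Let $f_t$ be $f$ evaluated at time $t$, let $\tau_x$ denote translation, and let $F\geqslant0$ be translation invariant. Then
$$\int Ff\,d\mathbb P=\iint\frac FM\,f\,(f_t\circ\tau_x)\,dx\,d\mathbb P=\int Ff_t\,d\mathbb P.$$
So the flow preserves the finite measure $f\mathbb P$ on translation invariant sets.

Let $x(t)$ be the coordinatewise smallest median of $\rho(t)$. Put $j=2\operatorname{Im}(\bar u\nabla u)$ and
$$\mathsf e=\rho+\rho^2+|\nabla u|^2+n^2+|\nabla\psi|^2+\psi^6.$$
By Birkhoff's theorem and dominated convergence, almost every solution has a mean velocity $c$, and in both time directions
$$\frac1{MT}\int_0^T\!\!\int j\to c,\qquad\lim_{R\to\infty}\lim_{|T|\to\infty}\frac1T\int_0^T\!\!\int_{|x-x(t)|>R}\mathsf e=0. \tag{8.2}$$
By Fubini's theorem, almost every solution also satisfies
$$\int_{|t|\geqslant1}\frac1{|t|}\int_{|t|/B\leqslant|x-x(t)|\leqslant B|t|}\rho\,dx\,dt<\infty\qquad\text{for all }B. \tag{8.3}$$
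We fix a solution with $u\neq0$ and with these properties.

We claim that $x(t)=ct+o(t)$. Let $\dot y=M^{-1}\int j$, $y(0)=0$ and $R=\varepsilon|T|$. Since $\int(j-\dot y\rho)=0$, we may subtract from the gradient of the cutoff its value at $x(t)$. This gives
$$\Big|\frac d{dt}\int\chi\Big(\frac{|x-y(t)|}R\Big)\rho\Big|\lesssim\frac1R\int\min\Big(1,\frac{|x-x(t)|}R\Big)\mathsf e.$$
By (8.2), the integral of the right side up to time $T$ is $o(1)$. So all but $o(1)$ of the mass at time $T$ lies within $o(T)$ of $cT$, and the claim follows.

### 8.3. The case $|c|\leqslant1$

The momentum density $\mathsf p=\frac12j+n\nabla\psi$ satisfies $\partial_t\mathsf p+\operatorname{div}\mathsf T=0$, where
$$\mathsf T=2\operatorname{Re}\nabla\bar u\otimes\nabla u+\nabla\psi\otimes\nabla\psi+\big(n\rho+\tfrac12n^2-\tfrac12|\nabla\psi|^2-\tfrac12\Delta\rho\big)I.$$
Moreover $\partial_t(n\psi)+\operatorname{div}(\psi\nabla\psi)=|\nabla\psi|^2-n^2-n\rho$. Both identities hold in the energy space by approximation.

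Let $R=\varepsilon T$. The quantity
$$\int\chi\Big(\frac{|x-ct|}R\Big)\big((x-ct)\cdot\mathsf p+n\psi\big)\,dx$$
is $O(R)$, and its time derivative is
$$2\|\nabla u\|_2^2+2\int n\rho+\tfrac12\|v\|_2^2-c\cdot\!\int\mathsf p+O\Big(R^{-2}+\Big(\int_{|x-ct|\geqslant R}\mathsf e\Big)^{1/6}\Big).$$
By (8.2) and the claim, the mean of the error over $[0,T]$ tends to zero. Also
$$\|\nabla u\|_2^2\geqslant\|\nabla|u|\|_2^2+\frac1{4M}\Big|\int j\Big|^2,$$
and by Jensen's inequality the mean of $\frac1{2M}|\int j|^2-\frac12c\cdot\int j$ is at least $-o(1)$. Since $\varepsilon$ is arbitrary,
$$\limsup_{T\to\infty}\frac1T\int_0^T\mathcal V\,dt\leqslant0.$$
By (8.2) and Sobolev's inequality, the mean of $\|\nabla|u|\|_2^2$ stays bounded below. This contradicts Lemma 8.1.

### 8.4. The case $|c|>1$

Let $\varphi=e^{-it|\nabla|}\varphi_0$, where $0\leqslant\hat\varphi_0\in C_c^\infty(\mathbb R^3\setminus0)$ is radial and nonzero. Put $\varphi_L=L^{-1}\varphi(t/L,x/L)$. Then
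$$|\varphi_L|\lesssim(L+|t|)^{-1}\langle(|x|-|t|)/L\rangle^{-2}.$$
For large $|t|$, points near the light cone are at distance $\sim|t|$ from $x(t)$. So (8.3) gives $\rho\varphi_L\in L^1(\mathbb R^4)$ and
$$\limsup_{L\to\infty}\iint_{|t|\geqslant BL}\rho|\varphi_L|\lesssim B^{-2}.$$

By (2.1), $i\partial_t\langle v,|\nabla|^{-1}\varphi_L\rangle=\langle\rho,\varphi_L\rangle$. The pairing on the left tends to zero in the mean as $t\to\pm\infty$, by (8.2) and the decay of free waves in $L^\infty$. Therefore $\iint\rho\bar\varphi_L=0$ for every $L$.

On $|t|\leqslant BL$ the mass concentrates within $o(L)$ of the line $x=ct$. Letting $L\to\infty$ and then $B\to\infty$, we obtain
$$0=\int_{\mathbb R}\varphi(t,ct)\,dt=\int\hat\varphi_0(\eta)\,\delta(c\cdot\eta-|\eta|)\,d\eta.$$
The last integral is positive because $|c|>1$. This contradiction proves Theorem 1.1. ∎
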